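\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cX}{{\cal X}}
\newcommand{\sR}{{\sf R}}
\newcommand{\Op}{O_\prec}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\Ry}{{\rm Ry}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Homogenization of the many-electron Schr\"odinger equation
in a semiconductor: excitons and optical absorption}
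\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a tight-binding crystal whose valence bands are filled with
electrons interacting through the unscreened Coulomb potential, in the
scaling of effective mass theory. We prove that the lowest excited levels
are those of a hydrogen atom made of an electron and a hole, the Wannier
exciton. We also prove that the absorption spectrum given by the Fermi
golden rule converges to Elliott's formula. The first result holds for
crystals of any polynomial size in the inverse coupling constant, and the
second one, for wide light beams, holds uniformly in the size of the
crystal. The proof combines a normal form, which exploits the positivity
of the electrostatic energy, with homogenization by Bloch wave test
functions.
\end{abstract}

\section{Introduction}

The purpose of this paper is to derive the absorption spectrum of a
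semiconductor, near its band gap, from the Schr\"odinger equation of all
its electrons. The model is the Hamiltonian
\begin{equation}\label{eq.H}
H=\sum_{x,y\in\Lambda}a_x^*\,h(x-y)\,a_y
+\frac\eps2\sum_{x,y\in\Lambda}w(x-y)\,Q_xQ_y ,
\qquad Q_x=a_x^*a_x-\nu ,
\end{equation}
on the fermionic Fock space over $\ell^2(\Lambda;\C^r)$. Here
$\Lambda=(\Z/L\Z)^3$ is the set of cells, and $a_x$ is the column of the
annihilation operators of the $r$ orbitals of a cell. The hopping matrix
$h$ has $r$ Bloch bands, the first $\nu$ of which lie below a gap. The
neutral crystal contains $\nu L^3$ electrons. The kernel $w$ is the Green
function of the lattice Laplacian, so that $w(x)\approx1/(4\pi|x|)$.

If we use the variable $X=\eps x$ and divide energies by $\eps^2$, the
period becomes $\eps$, the hopping term has size $\eps^{-2}$, and the
interaction becomes $1/(4\pi|X-Y|)$. This is the scaling in which
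effective mass theorems are obtained by homogenization \cite{ap}. In this
scaling Allaire and Vanninathan \cite{av} studied a single electron driven
by light at the frequency of an interband transition. They obtained two
Schr\"odinger equations, one for each band, coupled by the matrix element
$d^*$ of the Fermi golden rule.

A one-electron model predicts that absorption starts at the band gap and
grows like the square root of the excess energy. This is not what is
observed in a pure semiconductor at low temperature \cite{yc}. There is a
series of sharp lines below the gap, and the continuum starts at a
non-zero value. The reason is that the excited electron is attracted by
the hole which it leaves in the valence band. Wannier \cite{wannier}
proposed to describe this pair, the exciton, by the operator
\begin{equation}\label{eq.W}
H^*=-{\rm div}\big((A^*_++A^*_-)\nabla\big)-\frac1{4\pi|X|}
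\quad\mbox{in } L^2(\R^3),
\end{equation}
where $A^*_\pm$ are the inverse effective masses at the two band edges.
Elliott \cite{elliott} computed the resulting absorption, and Sham and
Rice \cite{sr} gave a formal many-body derivation of (\ref{eq.W}). This
theory is the standard account of the absorption edge. As far as we know
it has not been proved from a many-electron Hamiltonian, and mathematical
work on excitons, such as \cite{cdr}, starts from the two-body operator.

We describe our results in the isotropic case $A^*_++A^*_-=a\,{\rm Id}$.
Put $a_B=8\pi a$ and $\Ry=a/a_B^2$. Let $E_0$ be the ground state energy
of the neutral crystal, and $E_\pm$ the ground state energies with one
electron more or less. The true band gap is
\begin{equation}\label{eq.gap}
\Delta_\eps=E_++E_--2E_0 .
\end{equation}
Suppose that $\eps^{-1}\ll L\le\eps^{-M}$, where $M$ is arbitrary.
Theorem \ref{thm.main} shows that the lowest excited levels of zero
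momentum are
$$
E_0+\Delta_\eps-\eps^2\,\frac{\Ry}{n^2}+o(\eps^2),\qquad n=1,2,\dots,
$$
the $n$-th group containing $n^2$ levels. It also shows that the
transition rate per unit macroscopic volume, for light of frequency
$\Delta_\eps+\eps^2E$, converges as a measure in $E$ to a multiple of
\begin{equation}\label{eq.elliott}
\mu^*(dE)=\frac1{\pi a_B^3}\left(\sum_{n\ge1}\frac1{n^3}\,
\delta_{-\Ry/n^2}(dE)
+\frac{1_{E>0}\,dE}{2\,\Ry\,\big(1-e^{-2\pi\sqrt{\Ry/E}}\big)}\right).
\end{equation}
This is Elliott's formula, and the factor is $|d^*|^2$. In Theorem
\ref{thm.inf} we obtain the same formula for a wide beam with no upper
bound on $L$, so that the thermodynamic limit may be taken first.

Although $\eps$ is small, the interaction in (\ref{eq.H}) is not a small
operator. It acts on $\nu L^3$ electrons, while we have to locate
individual levels with precision $o(\eps^2)$. For interactions of short
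range, the stability of the gap is known \cite{hastings,ds}, and
quasi-particles have been constructed in related spin systems
\cite{yarotsky}. These results require summable interactions, which
excludes not only the Coulomb potential but also the interaction of a
charge with a dipole, or of two dipoles. Insulators with Coulomb forces
have been treated rigorously in mean field models, see \cite{cl}.

We first conjugate $H$ by a unitary operator which makes the filled
valence band an eigenvector to a high order in $\eps$. Local
transformations of this kind are well known for short range forces
\cite{dffr,teufel}. The new point is that the non-summable terms need not
be eliminated. They are linear or quadratic in the electric field of the
free charges, they keep this form under conjugation, and they are
controlled by the energy of this field. What remains is a few-body
problem. We reduce it to one electron and one hole by a Schur complement,
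and we pass to the limit with Bloch wave test functions in the manner of
\cite{ap,av}.

Section \ref{sec.bloch} contains the assumptions and the class of
operators with which we work. The main theorem is stated and proved in
Section \ref{sec.main}. Section \ref{sec.inf} deals with crystals of
arbitrary size.

\section{Bloch spectrum and Coulomb field}\label{sec.bloch}

Let $\Lambda^*=\{\theta\in\T^3: L\theta\in\Z^3\}$ and
$\hat u(\theta)=\sum_xu(x)e^{-2i\pi\theta\cdot x}$. We denote by $|x|$ and
$|\theta|$ the distances to the origin, and put $\langle x\rangle=1+|x|$.
On $\Lambda$, the $\nabla_j$ are the forward differences and the
$\nabla_j^*$ their adjoints.

The hopping term is given by a fixed smooth hermitian matrix
$\hat h(\theta)$ on $\T^3$, with
$\hat h(-\theta)=\overline{\hat h(\theta)}$. Let
$\lambda_1(\theta)\le\dots\le\lambda_r(\theta)$ be its eigenvalues and
$\psi_n(\theta)$ its normalized eigenvectors. We assume that the crystal
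has a direct, non-degenerate gap:
\begin{equation}\label{a1}
\left\{\begin{array}{ll}
(i)&\max\lambda_\nu<\min\lambda_{\nu+1},\\[1mm]
(ii)&\mbox{both extrema are attained only at $\theta=0$,}\\
&\mbox{where $\lambda_\nu$ and $\lambda_{\nu+1}$ are simple,}\\[1mm]
(iii)&A^*_+=\frac1{8\pi^2}\nabla\nabla\lambda_{\nu+1}(0)\ \mbox{ and }\
A^*_-=-\frac1{8\pi^2}\nabla\nabla\lambda_\nu(0)\ \mbox{ are positive definite.}
\end{array}\right.
\end{equation}
Adding a constant to $\hat h$, we arrange that
$\lambda_{\nu+1}(0)=-\lambda_\nu(0)=\gamma>0$. Light couples to
$J=\sum a_x^*\,j(x-y)\,a_y$, where $\hat j$ is a fixed smooth hermitian
matrix. For the current in the first direction,
$\hat j=\frac1{2\pi}\partial_{\theta_1}\hat h$. The coupling coefficient
is
\begin{equation}\label{eq.d}
d^*=\overline{\psi_{\nu+1}(0)}\cdot\hat j(0)\psi_\nu(0).
\end{equation}
An example with $|d^*|=1$ is
$\hat h=(1+4\sum_j\sin^2\pi\theta_j)\sigma_3+\sin(2\pi\theta_1)\sigma_2$,
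where $\sigma_2,\sigma_3$ are Pauli matrices.

We use the following theorem of \cite{fmp}: a smooth family of orthogonal
projections on $\T^3$ with $P(-\theta)=\overline{P(\theta)}$ has a smooth
periodic orthonormal frame with the same symmetry. The valence and
conduction subspaces therefore have bases of real, rapidly decaying
Wannier functions. For $\alpha=(x,i)\in\Lambda\times\{1,\dots,r\}$, let
$c_\alpha^*$ create an {\em electron} in the corresponding conduction
orbital if $i>\nu$, and a {\em hole} in the corresponding valence orbital
if $i\le\nu$. The filled valence band $\Omega_0$ is the vacuum of the
$c_\alpha$. Let $\cN=\sum c_\alpha^*c_\alpha$, and let $q_x$ be the number
of electrons minus the number of holes in the cell $x$. The total charge
is $\sum q_x=\sum Q_x$.

Up to a constant, the hopping term is the second quantization $H_0$ of a
smooth matrix $t(\theta)=t_+(\theta)\oplus t_-(\theta)$. The lowest
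eigenvalues of the two blocks are $\lambda_{\nu+1}$ and $-\lambda_\nu$, so
$H_0\ge\gamma\cN$. An operator is called {\em real} if it has real
coefficients as a polynomial in the $c_\alpha,c_\alpha^*$. We write
$\tau_x$ for the translation of operators, and we measure total momenta
from that of $\Omega_0$.

The Coulomb kernel is defined by $\hat w(0)=0$ and
$\hat w=1/\omega$ elsewhere on $\Lambda^*$, where
$\omega(\theta)=4\sum_j\sin^2\pi\theta_j$. In view of Section
\ref{sec.inf} we introduce a cutoff $R$. Throughout, $L$ and $R$ are
functions of $\eps$ such that
\begin{equation}\label{eq.R}
R\le L,\qquad \eps R\to\infty,\qquad
R\ \mbox{is at most a fixed power of }\ 1/\eps .
\end{equation}
Fix a smooth radial function $0\le\chi\le1$, equal to $0$ for
$|\xi|\le1/2$ and to $1$ for $|\xi|\ge1$. Define real kernels by
$$
\hat w_R(\theta)=\frac{\chi(R\theta)^2}{\omega(\theta)},\qquad
\hat k_j(\theta)=\big(e^{2i\pi\theta_j}-1\big)\frac{\chi(R\theta)}{\omega(\theta)} ,
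$$
and put
$$
V_R=\frac12\sum_{x,y}w_R(x-y)Q_xQ_y=\frac12\sum_{x,j}(k_j*Q)(x)^2,
\qquad H_R=H_0+\eps V_R .
$$
For $R=L$ we have $w_R=w$, and $H_R=H$ up to a constant. A dyadic
decomposition of the symbols, followed by periodization, gives the
standard bounds
\begin{equation}\label{eq.kernel}
|w_R(x)|\le\frac C{\langle x\rangle},\quad
|k(x)|\le\frac C{\langle x\rangle^2},\quad
\|k\|_{\ell^1}\le CR,\quad
\|\nabla k\|_{\ell^1}\le C\log R .
\end{equation}
Moreover $\hat k(0)=0$ and $|\hat k(\theta)|\le C/|\theta|$. Since $w_R$
differs from the Green function of $\Z^3$ by $O(1/R)$, we have
$\eps^{-1}w_R(\lfloor X/\eps\rfloor)\to1/(4\pi|X|)$ for $X\ne0$. Finally,
Hardy's inequality on $\Z^3$, applied after a cutoff, gives
\begin{equation}\label{eq.hardy}
\|\langle x\rangle^{-1}u\|_{\ell^2(\Lambda)}
\le C\|\nabla u\|_{\ell^2(\Lambda)}+CL^{-1}\|u\|_{\ell^2(\Lambda)} .
\end{equation}

The field of the free charges and its energy are
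$$
\cE_j(x)=(k_j*q)(x),\qquad
V_0=\frac12\sum_{x,j}\cE_j(x)^2=\frac12\sum_{x,y}w_R(x-y)q_xq_y .
$$
They are diagonal in the basis of occupation numbers and vanish on
$\Omega_0$. Also $|\cE_j(x)|\le C\cN$, $V_0\le C\cN^2$ and
$\sum_x\cE_j(x)=0$.

\medskip\noindent{\bf Notation:} we write $f\prec g$, or $f=\Op(g)$, if
$|f|\le C|\log\eps|^Cg$ with $C$ independent of $\eps$.

\medskip
By a {\em monomial} we mean, unless otherwise stated, a normal ordered
product $m=c^*\cdots c^*\,c\cdots c$ which commutes with the total charge.
Its degree is even, and $[q_x,m]=\sigma_m(x)m$ for an integer valued
function $\sigma_m$ of sum zero. Its {\em length} measures how far it
displaces charge:
$$
\ell(m)=1+\min\Big\{\|\pi\|_{\ell^1}:\ \pi:\Lambda\to\Z^3,\
\sigma_m=\sum_j\nabla_j^*\pi_j\Big\}.
$$
For a polynomial $Y=\sum y_mm$ we put $|Y|_s=\sum|y_m|\,\ell(m)^s$, so
that $\|Y\|\le|Y|_0$. All our polynomials have a degree bounded
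independently of $\eps$. A {\em creation polynomial} is one which contains
no annihilator.

A {\em density} is a polynomial $D$ with $|D|_s\prec1$ for every $s\ge0$.
No decay is required between neutral groups of factors. For instance, the
sum over $y$ of products of two dipoles, at $0$ and $y$, with coefficients
$\nabla k(y)$, is a density. We write $\overline D=\sum_x\tau_xD$ and
introduce the two linear spaces
$$
\cA=\big\{\overline D\big\},\qquad
\cB=\Big\{\sum_{x,j}\cE_j(x)\,\tau_xD_j+\overline D\Big\},
$$
where $D$ and the $D_j$ range over densities. Note that $H_0\in\cA$, and
that the elements of $\cB$ have norm $\Op(RL^3)$.

\begin{lemma}\label{lem.alg}
Let $Y$ be a polynomial, $D$ a density and $s\ge0$.

\noindent{\rm(a)} $|DY|_s+|YD|_s+\sum_x|[\tau_xD,Y]|_s\prec|Y|_s$.

\noindent{\rm(b)} $[q_x,Y]=\sum_j\nabla_j^*Y_j(x)$ with
$\sum_{x,j}|Y_j(x)|_s\le|Y|_{s+1}$, and
$\sum_x|[\cE_j(x),Y]|_s\prec|Y|_{s+1}$.

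\noindent{\rm(c)} $Q_x=q_x+\sum_j\nabla_j^*\tau_xP_j$ for some real
self-adjoint densities $P_j$.

\noindent{\rm(d)} $V_R-V_0\in\cB$, $[V_0,\cA]\subset\cB$ and
$[\cB,\cA]\subset\cB$.

\noindent{\rm(e)} Let $Y$ be a creation polynomial whose terms have degree
at least $n\ge2$, and let $|z|\le(n-1)\gamma$. There is a creation
polynomial $Y'$ with $[H_0,Y']-zY'=Y$ and $|Y'|_s\le C|Y|_s$. It is real
if $Y$ and $z$ are.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem.alg}.}
(a) Normal ordering of $mm'$ gives a bounded number of monomials. They all
have the charge displacement $\sigma_m+\sigma_{m'}$, hence a length at
most $\ell(m)+\ell(m')$. Monomials with no cell in common commute, and
only a bounded number of translates of $m$ meet $m'$.

(b) Take $Y_j(x)=\sum y_m\pi_{m,j}(x)m$, where $\pi_m$ is a minimizer in
the definition of $\ell(m)$. Then use $\|\nabla k\|_{\ell^1}\prec1$.

(c) The polynomial $Q_0-q_0$ is real and quadratic, its coefficients decay
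rapidly away from the origin, and the sum of its translates is zero. Fix
an order for the two factors of each monomial, and translate the monomial
one step at a time until its first factor is in the cell $0$. The
polynomial so obtained vanishes, because its translates have sum zero and
involve distinct monomials. The steps add up to the required divergence.
We may replace $P_j$ by its self-adjoint part.

(d) By (c) and (\ref{eq.kernel}), $(k_j*Q)(x)=\cE_j(x)+\tau_xD_j$ for some
densities $D_j$. By (a) and (b), the commutators $[\overline D,D']$,
$[\cE_j(0),\overline D]$ and $[\cE_j(0),D]$ are densities. The three
statements follow from the Leibniz rule.

(e) In degree $n'\ge n$, multiply the Fourier transform of the
coefficients by the smooth matrix
$(t(\theta_1)+\dots+t(\theta_{n'})-z)^{-1}$, each $t$ acting on its own
index. This is a convolution with a rapidly decaying kernel, which
preserves the charge of each factor. Moving a factor by one step changes
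the length by at most one. $\Box$

\section{Main result}\label{sec.main}

Our a priori estimates come from the following normal form.

\begin{lemma}\label{lem.nf}
Let $K\ge2$. There are a real anti-self-adjoint $S\in\eps\cA$ and a number
$E_*$ such that $U=e^S$ satisfies
\begin{equation}\label{eq.nf}
\|U^*H_RU-E_*-\cH\|\prec\eps^KRL^3,\qquad \cH=H_0+\eps W,
\end{equation}
with
\begin{equation}\label{eq.nfW}
W=V_0+\sum_{x,j}\Big(\cE_j(x)\,\tau_xB_j+\tau_xB_j^*\;\cE_j(x)\Big)+\overline D .
\end{equation}
Here $B_j$ and $D$ are real densities, each monomial of $B_j$ contains an
annihilator, and each monomial of $D$ contains both an annihilator and a
creator. Moreover $W\Omega_0=0$ and, for every fixed $n$,
\begin{equation}\label{eq.apriori}
\cH\ge\big(\gamma-\Op(\eps)\big)\cN+\frac\eps2V_0,\qquad
\|W1_{\cN\le n}\|\prec1 .
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem.nf}.}
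We look for $S=\sum_{n=1}^{K-1}\eps^nS_n$ with $S_n\in\cA$, and expand
$e^{-S}(H_0+\eps V_R)e^S$ in iterated commutators. The coefficient of
$\eps^n$ is $[H_0,S_n]+Y_n$, where $Y_1=V_R$ and $Y_n$ depends only on
$S_1,\dots,S_{n-1}$. By Lemma \ref{lem.alg}, $Y_n-\delta_{n1}V_0$ is a
real self-adjoint element of $\cB$.

After symmetrization, such an element has the form
$\sum\cE_j(x)\tau_xD_j+\overline{D'}$ with real self-adjoint $D_j$. The
constant terms of the $D_j$ drop out, since $\sum_x\cE_j(x)=0$. We may
thus write $D_j=B_j+B_j^*$, with an annihilator in each monomial of $B_j$.
Commuting $\cE_j$ through $B_j^*$ only changes $D'$. Hence
$Y_n-\delta_{n1}V_0$ is the sum of terms of the last two types in
(\ref{eq.nfW}), of a constant, and of $\overline Y+\overline Y^*$ for a
real creation density $Y$ without constant term. By Lemma
\ref{lem.alg}(e) there is a density $Y'$ with $[H_0,Y']=-Y$. The choice
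$S_n=\overline{Y'}-\overline{Y'}^*$ cancels $\overline Y+\overline Y^*$.

Let $E_*+\cH$ be the sum of the terms of order less than $K$. The Taylor
remainder of a unitary conjugation is bounded by the norm of the first
omitted commutator, and (\ref{eq.nf}) follows.

If a monomial $m$ ends with $c_\alpha$, then
$\sum_x\|(\tau_xm)\Psi\|^2\le\|\cN^{1/2}\Psi\|^2$. Summing over monomials
and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq.rel}
\begin{array}{rcl}
|\langle\Psi',\overline D\Psi\rangle|&\prec&\|\cN^{1/2}\Psi'\|\,\|\cN^{1/2}\Psi\|,\\[1mm]
\displaystyle\Big|\sum_{x}\langle\Psi',\cE_j(x)(\tau_xB_j)\Psi\rangle\Big|
&\prec&\|V_0^{1/2}\Psi'\|\,\|\cN^{1/2}\Psi\| .
\end{array}
\end{equation}
Therefore $W\ge\frac12V_0-\Op(1)\cN$. The second bound in
(\ref{eq.apriori}) also follows from (\ref{eq.rel}), because $W$ changes
$\cN$ by a bounded amount and $V_0\le C\cN^2$. Finally, each term of
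(\ref{eq.nfW}) vanishes on $\Omega_0$. $\Box$

\medskip
For a polynomial $Y$, let $\widetilde Y$ be the sum of the terms of order
less than $K$ in the expansion of $U^*YU$. By Lemma \ref{lem.alg}(a),
\begin{equation}\label{eq.tilde}
\|U^*YU-\widetilde Y\|\prec\eps^K|Y|_0,\qquad
|\widetilde Y-Y|_s\prec\eps|Y|_s .
\end{equation}

The operator $H^*$ defined by (\ref{eq.W}) has domain $H^2(\R^3)$. It has
infinitely many negative eigenvalues $e_1\le e_2\le\dots$, which we repeat
according to their multiplicity. Since the Dirac mass $\delta$ at the
origin is continuous on $H^2(\R^3)$, there is a spectral measure $\mu^*$
with
\begin{equation}\label{eq.mu}
\int\frac{\mu^*(dE)}{|E-\zeta|^2}=\|(H^*-\zeta)^{-1}\delta\|_{L^2(\R^3)}^2 ,
\qquad\zeta\notin\R .
\end{equation}
In the isotropic case, the values of the Coulomb wave functions at the
origin give (\ref{eq.elliott}), see \cite{elliott}. We can now state our
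main result.

\begin{theorem}\label{thm.main}
Assume (\ref{a1}), and let $\eps\to0$ with $\eps L\to\infty$ and
$L\le\eps^{-M}$ for some fixed $M$. For small $\eps$ the neutral crystal
has a unique ground state $\Omega$, and the gap (\ref{eq.gap}) tends to
$2\gamma$. Furthermore:

\noindent{\rm(a)} Let $E_n(p)$ be the $n$-th excited level of the neutral
crystal with total momentum $p\in\Lambda^*$. If $p/\eps\to\xi_0$, then for
each $n\ge1$
\begin{equation}\label{eq.levels}
E_n(p)=E_0+\Delta_\eps+\eps^2\big(e_n+4\pi^2A^*\xi_0\cdot\xi_0\big)+o(\eps^2),
\end{equation}
where $(A^*)^{-1}=(A^*_+)^{-1}+(A^*_-)^{-1}$. The spectral gap of the
neutral crystal is $\Delta_\eps+\eps^2e_1+o(\eps^2)$.

\noindent{\rm(b)} Let $(\Omega')$ be an orthonormal basis of excited
eigenstates of the neutral crystal, with energies $E'$. For every
continuous $f$ with $f(E)=O(E^{-2})$ at infinity,
\begin{equation}\label{eq.abs}
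\lim_{\eps\to0}\ \frac1{(\eps L)^3}\sum_{\Omega'}
|\langle\Omega',J\Omega\rangle|^2\,
f\Big(\frac{E'-E_0-\Delta_\eps}{\eps^2}\Big)=|d^*|^2\int f\,d\mu^* .
\end{equation}
\end{theorem}

\begin{remark}\rm
The sum in (\ref{eq.abs}) is the Fermi golden rule for the interacting
crystal. Add to $H$ the time oscillating potential
$\eps^2\Re\big(\vartheta(\eps^2t)e^{-i\Delta_\eps t}\big)J$, where the
envelope $\vartheta$ is smooth and compactly supported. To second order in
$\vartheta$, and up to a negligible non-resonant term, the probability of
excitation per unit macroscopic volume is the left hand side of
(\ref{eq.abs}) with $f(E)=\frac14|\int\vartheta(t)e^{iEt}dt|^2$. Its limit
is the final mass of the solution of
$$
i\frac{\partial v}{\partial t}=H^*v+\frac12\,d^*\vartheta(t)\,\delta ,
\qquad v=0\ \mbox{ for }t\ll0 .
$$
In the regime of linear response, this equation is the many-electron
counterpart of the homogenized system of \cite{av}.
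\end{remark}

\begin{remark}\rm
The threshold $\Delta_\eps$ cannot in general be replaced by the
one-electron gap $2\gamma$. The interaction shifts the gap at order
$\eps$, which is much more than the binding energy. On the other hand, the
screening of the Coulomb force by the valence electrons is a correction of
higher order, and it does not appear in (\ref{eq.W}).
\end{remark}

\begin{remark}\rm
The results and their proofs are unchanged if we add $\eps\overline D$ to
$H$, where $D$ is a real self-adjoint density. This includes any real
interaction of finite range. Our electrons have no spin and a finite
number of bands. We do not treat degenerate band edges, the operator
$-\Delta+c(x)$ with all its bands, or the nonlinear response to light.
\end{remark}

\noindent{\bf Proof of Theorem \ref{thm.main}.}
The first five steps concern the operator $\cH$ only, and they hold for
any $L$ and $R$ satisfying (\ref{eq.R}). In these steps we write $w$ for
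$w_R$.

\step{First step: elimination of the virtual pairs.}
We consider the sectors of total charge $\pm1$, for which we put $n=1$,
and the orthogonal complement of $\Omega_0$ in the neutral sector, for
which we put $n=2$. They are invariant under $\cH$. In each of them, let
$\Pi$ be the projection on $\cN=n$ and $\Pi^\perp$ the projection on
$\cN\ge n+2$. By (\ref{eq.apriori}),
$\sR(z)=(\Pi^\perp\cH\Pi^\perp-z)^{-1}\Pi^\perp$ is uniformly bounded for
$|z-n\gamma|\le\gamma$. Introduce the Schur complement
$$
F(z)=\Pi\cH\Pi-\eps^2\,\Pi W\sR(z)W\Pi .
$$
For non-real $z$, the solution of $(\cH-z)\Phi=\Xi$ is given by
\begin{equation}\label{eq.schur}
\Pi\Phi=(F(z)-z)^{-1}\Pi\big(\Xi-\eps W\sR(z)\Xi\big),\qquad
\Pi^\perp\Phi=\sR(z)\big(\Xi-\eps W\Pi\Phi\big).
\end{equation}
If $|z-n\gamma|\prec\eps$, the resolvent identity and (\ref{eq.apriori})
yield
\begin{equation}\label{eq.F}
\|F(z)-F\|\prec\eps^3,\qquad F=\Pi\cH\Pi-\eps^2G,\qquad
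G=\Pi W\Pi^\perp(H_0-n\gamma)^{-1}\Pi^\perp W\Pi ,
\end{equation}
and $\|G\|\prec1$. For real $z$, the operators $\cH-z$ and $F(z)-z$ have
the same number of negative eigenvalues, and this holds for each total
momentum. Consequently, the eigenvalues of $F$ which are
$n\gamma+\Op(\eps)$ agree with the eigenvalues of $\cH$ of the same rank,
up to $\Op(\eps^3)$.

\step{Second step: one particle.}
In the sector of charge $\pm1$, $\Pi W\Pi$ is a convolution operator with
a real kernel $\Sigma_\pm$. Apart from $V_0$, which gives the constant
$w(0)/2$, only the quadratic monomials $c^*c$ of $D$ and $B_j$ contribute
to it, and they do so with bounded values of the field. Hence
$\sum_x\langle x\rangle^s|\Sigma_\pm(x)|\prec1$ for all $s$. It follows
that $\hat\Sigma_\pm$ extends to a hermitian matrix on $\T^3$, whose
derivatives are $\Op(1)$ and which satisfies
$\hat\Sigma_\pm(-\theta)=\overline{\hat\Sigma_\pm(\theta)}$.

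The lowest eigenvalue of $t_\pm+\eps\hat\Sigma_\pm$ is therefore even in
$\theta$. By (\ref{a1}) it is simple near $0$, and it attains its minimum
$\gamma_\pm=\gamma+\Op(\eps)$ exactly at $0$, with Hessian
$8\pi^2A^*_\pm+o(1)$. Let $v_\pm(\theta)$ be a smooth normalized
eigenvector near $0$, and let $v_\pm=v_\pm(0)$. We choose it real and
convergent as $\eps\to0$. The matrix
$T_\pm=t_\pm+\eps\hat\Sigma_\pm-\gamma_\pm$ satisfies
\begin{equation}\label{eq.T}
C^{-1}\big(|\theta|^2+1-v_\pm v_\pm^*\big)\le T_\pm(\theta)\le
C\big(|\theta|^2+1-v_\pm v_\pm^*\big).
\end{equation}

The operator $G$ is also a Fourier multiplier $G_\pm(\theta)$. To study
its regularity we use the twist $Z=\exp(2i\pi\sum_x\theta\cdot x\,q_x)$ of
\cite{lsm}, with $\theta\in\Lambda^*$. It commutes with $\cE$ and $\cN$,
and it shifts the momentum of a single particle by $\pm\theta$.
Conjugation by $Z$ multiplies a monomial $m$ by a phase
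$1+O(|\theta|\ell(m))$. By (\ref{eq.rel}), it thus changes $W$ and $H_0$
by $\Op(|\theta|)$ on vectors with a bounded number of particles. Hence
\begin{equation}\label{eq.lip}
\|G_\pm(\theta)-G_\pm(0)\|\prec|\theta| .
\end{equation}
Put $g_\pm=v_\pm^*G_\pm(0)v_\pm$. We have
$F=\gamma_\pm+T_\pm-\eps^2G_\pm$. By (\ref{eq.T}), (\ref{eq.lip}) and the
first step, the lowest eigenvalue of $\cH$ in the sector of charge $\pm1$
is
\begin{equation}\label{eq.one}
\gamma_\pm-\eps^2g_\pm+\Op(\eps^3).
\end{equation}
We define $\Delta=\gamma_++\gamma_--\eps^2(g_++g_-)$.

Let $c_\pm^*(\theta)$ create a normalized plane wave with momentum
$\theta$ and internal state $v_\pm$. Its cloud of virtual particles is
$\Psi_\pm(\theta)=\Pi^\perp Wc^*_\pm(\theta)\Omega_0$. Put
$\kappa=\eps^{1/3}$, call a momentum {\em soft} if it is at most $\kappa$,
and let $\cN_\kappa$ count the particles with a soft momentum. We claim
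that
\begin{equation}\label{eq.cloud}
\|\cN_\kappa^{1/2}\Psi_\pm(\theta)\|^2\prec\kappa .
\end{equation}
Indeed, by (\ref{eq.nfW}), the vector $\Pi^\perp Wc^*_\alpha\Omega_0$ with
$\alpha=(0,i)$ is a linear combination, with coefficients of $\ell^1$ norm
$\Op(1)$, of vectors of two kinds. The first ones are products of $n'\ge3$
creators applied to $\Omega_0$. They come from the monomials with one
annihilator. The second ones are
$\sum_yk_j(y)(\tau_ym)c_\alpha^*\Omega_0$, where $m$ is a creation
monomial of $B_j^*$ of degree $n'-1\ge2$.

In both cases, the corresponding part of $\Psi_\pm(\theta)$ is the
antisymmetrization of a function of the momenta
$\theta_1,\dots,\theta_{n'}$ which is supported in $\sum\theta_i=\theta$
and bounded by
$$
CL^{-3(n'-1)/2}\big(1+|\hat k(\theta-\theta_1)|\big).
$$
There are at least two free momenta, and
$L^{-3}\sum_{|\theta_1|\le\kappa}|\hat k(\theta-\theta_1)|^2\le C\kappa$.
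The squared norm of this function on the set $|\theta_i|\le\kappa$ is
therefore at most $C\kappa$ for each $i$. This proves (\ref{eq.cloud}).

\step{Third step: one electron and one hole.}
A neutral vector with $\cN=2$ is a function $\varphi(x,y)$ of the
positions of the electron and the hole, with values in
$\C^{r-\nu}\otimes\C^\nu$. Put
$$
\cK=\eps^{-2}\big(T_+\otimes1+1\otimes T_-\big),\qquad
\|\varphi\|_*^2=\|\varphi\|^2+\langle\varphi,\cK\varphi\rangle .
$$
We shall prove that
\begin{equation}\label{eq.pair}
F=\Delta+\eps^2\big(\cK-\eps^{-1}w(x-y)+\cR\big),
\end{equation}
with
\begin{equation}\label{eq.rem}
|\langle\varphi',\cR\varphi\rangle|\prec
\eps^{1/6}\|\varphi'\|\,\|\varphi\|+\eps^{2/3}\|\varphi'\|_*\|\varphi\|_* .
\end{equation}
By (\ref{eq.hardy}) and (\ref{eq.T}), we have for every $x_0\in\Lambda$
\begin{equation}\label{eq.hardy2}
\|\langle x-y-x_0\rangle^{-1}\varphi\|\le C\eps\|\varphi\|_* .
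\end{equation}

Write $W$ in normal order, and let $W^{(i)}$ be the sum of its terms with
exactly $i$ annihilators. On a pair only $W^{(1)}$ and $W^{(2)}$ act.
The first one acts on each particle separately, and its contribution to
$\Pi W\Pi$ is $\Sigma_+\otimes1+1\otimes\Sigma_-$. The part of $W^{(2)}$
which comes from $V_0$ is $-w(x-y)$. The rest of $W^{(2)}\varphi$ is a
linear combination, with coefficients of $\ell^1$ norm $\Op(1)$, of
vectors of the two following kinds. We omit the orbital indices, and
$m^+$ denotes a non-empty product of creators.

If a monomial of $D$, $B_j$ or $B_j^*$ annihilates both particles, we get
$$
\sum_z\varepsilon(z)\,\varphi(z+x_1,z+x_2)\,(\tau_zm^+)\Omega_0 ,
$$
where $\varepsilon(z)$ is $1$ or a bounded value of the field. If a
monomial of $B_j$ or $B_j^*$ annihilates one particle, and $\cE_j$ is the
field of the other one, we get
$$
\sum_{z,y}k_j(z-y)\,\varphi(z+x_1,y)\,(\tau_zm^+)\,c_y^*\,\Omega_0 ,
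$$
or the same expression with the two particles exchanged.

In each of these sums, a given configuration occurs a bounded number of
times. By (\ref{eq.hardy2}) the sums have norm at most
$C\eps\|\varphi\|_*$. Their scalar products with a pair $\varphi'$ are at
most $C\eps^2\|\varphi'\|_*\|\varphi\|_*$. For the second kind this uses
$|k|\le C\langle\cdot\rangle^{-2}$, one power of the weight being given to
each function. Thus
\begin{equation}\label{eq.conn}
|\langle\varphi',(W^{(2)}+w)\varphi\rangle|\prec\eps^2\|\varphi'\|_*\|\varphi\|_*,
\qquad
\|\Pi^\perp W^{(2)}\varphi\|\prec\eps\|\varphi\|_* .
\end{equation}
The first bound shows that the contribution of $\Pi\cH\Pi$ to $\cR$
satisfies (\ref{eq.rem}). It remains to prove (\ref{eq.rem}) for the
operator $G-g_+-g_-$.

Let $\varphi_s$ be the projection of $\varphi$ on the states in which both
momenta are soft and the internal state is $v_+\otimes v_-$. By
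(\ref{eq.T}), $\|\varphi-\varphi_s\|\le C\eps\kappa^{-1}\|\varphi\|_*$ and
$\|\varphi_s\|_*\le C\|\varphi\|_*$. Since $\|G\|\prec1$ and
$\eps/\kappa=\eps^{2/3}$, we may assume that $\varphi'=\varphi'_s$ and
$$
\varphi=\sum_{|\theta|,|\theta'|\le\kappa}
\hat\varphi(\theta,\theta')\,c_+^*(\theta)c_-^*(\theta')\Omega_0 .
$$
Let $C_\pm(\theta)$ be the polynomial in the creators such that
$C_\pm(\theta)\Omega_0=1_{\cN_\kappa=0}\Psi_\pm(\theta)$. Let
$C'_\pm(\theta)$ be associated in the same way with
$(H_0-\gamma)^{-1}C_\pm(\theta)\Omega_0$. Put
$$
I\varphi=\sum\hat\varphi(\theta,\theta')
\big(C_+(\theta)c_-^*(\theta')+c_+^*(\theta)C_-(\theta')\big)\Omega_0 ,
$$
and define $I'$ similarly with $C'_\pm$.

Tensor products of vectors with definite momenta $\theta$ and $\theta'$
are orthogonal for distinct $(\theta,\theta')$, and antisymmetrization is
bounded in bounded degree. Therefore (\ref{eq.cloud}) and (\ref{eq.conn})
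give
$$
\|\Pi^\perp W\varphi-I\varphi\|\prec\kappa^{1/2}\|\varphi\|+\eps\|\varphi\|_* .
$$
Since $(t_\pm(\theta)-\gamma)v_\pm=\Op(\kappa)$ for soft $\theta$, we also
have $\|(H_0-2\gamma)I'\varphi-I\varphi\|\prec\kappa\|\varphi\|$.

Now each term of $I\varphi$ or $I'\varphi$ contains exactly one soft
particle. The charge and momentum of this particle, together with the
total momentum, identify the term. So there are no cross terms, and
$$
\langle I\varphi',I'\varphi\rangle=\sum\overline{\hat\varphi'}\hat\varphi\,
\big(\langle C_+(\theta)\Omega_0,C_+'(\theta)\Omega_0\rangle
+\langle C_-(\theta')\Omega_0,C_-'(\theta')\Omega_0\rangle\big).
$$
By (\ref{eq.cloud}) and (\ref{eq.lip}), the bracket equals
$g_++g_-+\Op(\kappa)$. As $\kappa^{1/2}=\eps^{1/6}$, this proves
(\ref{eq.rem}).

\step{Fourth step: the homogenized operator.}
For total momentum $p$, write
$\varphi=L^{-3/2}e^{2i\pi p\cdot y}u(x-y)$. Then $\cK$ acts on $u$ with
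the symbol
$\eps^{-2}(T_+(\theta)\otimes1+1\otimes T_-(p-\theta))$. Put
$h_\eps=\cK-\eps^{-1}w+\cR$. By (\ref{eq.kernel}) and (\ref{eq.hardy2}),
$\|\eps^{-1}wu\|\le C\|u\|_*$. Together with (\ref{eq.rem}), this gives,
uniformly in $p$,
\begin{equation}\label{eq.coer}
\langle u,h_\eps u\rangle\ge\tfrac12\|u\|_*^2-C\|u\|^2 .
\end{equation}

Suppose that $p/\eps\to\xi_0$. We identify $u$ with the function
$\eps^{-3/2}u(\lfloor X/\eps\rfloor)$ on the centered cube of side
$\eps L$, extended by zero to $\R^3$. This is an isometry into $L^2$. Let
$v=\lim v_+\otimes v_-$, and let us say that $u$ converges to a scalar
function $u^*$ if it converges to $u^*v$. By (\ref{eq.T}) and the discrete
Rellich theorem, a sequence with $\|u\|_*\le C$ has a subsequence which
converges to some $u^*\in H^1(\R^3)$, weakly in $L^2$ and strongly in
$L^2_{loc}$.

Let $\beta$ be the Fourier multiplier on $\R^3$ with symbol
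$$
\beta(\xi)=4\pi^2\big(A^*_+\xi\cdot\xi+A^*_-(\xi_0-\xi)\cdot(\xi_0-\xi)\big),
\qquad \beta_0=\min\beta=4\pi^2A^*\xi_0\cdot\xi_0 .
$$
Multiplication by a plane wave conjugates $\beta-1/(4\pi|X|)$ to
$H^*+\beta_0$. Also $\cK\ge\beta_0-o(1)$. Given $\phi^*$ with
$\widehat{\phi^*}\in C_c^\infty(\R^3)$, we define the test function $\phi$
by
\begin{equation}\label{eq.test}
\hat\phi(\theta)=\eps^{-3/2}\,\widehat{\phi^*}(\theta/\eps)\,
v_+(\theta)\otimes v_-(p-\theta).
\end{equation}
Then $\phi\to\phi^*$ and $\cK\phi\to\beta\phi^*$ strongly in $L^2$.

Next, let $\phi$ be any sequence with $\|\phi\|_*\le C$ and weak limit
$\phi^*$. Then $\eps^{-1}w\phi$ is bounded in $L^2$, converges weakly to
$\phi^*/(4\pi|X|)$, and has norm at most $C/R_1$ outside the ball of
radius $R_1$. Hence, if $\tilde u$ is bounded in $L^2$ and converges to
$\tilde u^*$ in $L^2_{loc}$,
\begin{equation}\label{eq.coul}
\langle\phi,\eps^{-1}w\tilde u\rangle\to
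\int\frac{\overline{\phi^*}\,\tilde u^*}{4\pi|X|}\,dX .
\end{equation}

We deduce the following {\em convergence principle}. Let
$\zeta_\eps\to\zeta\notin[\beta_0,\infty)$. Let $\tilde u$ be as above,
with $\|\tilde u\|_*\le C\eps^{-1/2}$. Suppose that $\|u\|_*\le C$ and
$$
(\cK-\zeta_\eps)u=(\eps^{-1}w-\cR)\tilde u .
$$
Then $u$ converges strongly in $L^2$ to the solution $u^*\in H^1$ of
$(\beta-\zeta)u^*=\tilde u^*/(4\pi|X|)$.

To see this, note that by (\ref{eq.rem}) the term $\cR\tilde u$ is
$\Op(\eps^{1/6})$ when tested against any $\phi$ with $\|\phi\|_*\le C$.
The functions (\ref{eq.test}) and the limit (\ref{eq.coul}) then identify
the weak limit $u^*$. Now take $\phi=(\cK-\overline{\zeta_\eps})^{-1}u$.
It satisfies $\|\phi\|_*\le C$, and the same test functions show that its
weak limit is $\phi^*=(\beta-\overline\zeta)^{-1}u^*$. Using
(\ref{eq.coul}) again,
$$
\|u\|^2=\langle\phi,(\cK-\zeta_\eps)u\rangle
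\to\langle\phi^*,(\beta-\zeta)u^*\rangle=\|u^*\|^2 ,
$$
so the convergence is strong.

We can now find the limit of the $n$-th eigenvalue of $h_\eps$. The
min-max principle, with the test functions (\ref{eq.test}), shows that it
is at most $\beta_0+e_n+o(1)$. Take orthonormal eigenvectors for the first
$n$ eigenvalues. They are bounded in $\|\cdot\|_*$ by (\ref{eq.coer}).
Along a subsequence, their eigenvalues have limits below $\beta_0$, and
the convergence principle applies with $\tilde u=u$. The limits are $n$
orthonormal eigenfunctions of $\beta-1/(4\pi|X|)$. So the $n$-th
eigenvalue tends to $\beta_0+e_n$. By (\ref{eq.pair}) and the first step,
the $n$-th excited level of $\cH$ with momentum $p$ is
\begin{equation}\label{eq.lev}
\Delta+\eps^2(\beta_0+e_n)+o(\eps^2).
\end{equation}
By (\ref{eq.T}) and (\ref{eq.coer}), $h_\eps\ge C^{-1}|p/\eps|^2-C$. The
lowest excited level therefore has a momentum $O(\eps)$, and it equals
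$\Delta+\eps^2e_1+o(\eps^2)$.

\step{Fifth step: the response to light.}
Write $J=\overline{j_0}$ with the self-adjoint quadratic density
$j_0=\frac12\sum_y\big(a_0^*j(-y)a_y+a_y^*j(y)a_0\big)$. With the notation
of (\ref{eq.tilde}), let $\Xi(p)$ be the component orthogonal to
$\Omega_0$ of
$$
L^{-3/2}\sum_xe^{2i\pi p\cdot x}\big(\tau_x\widetilde{j_0}\big)\Omega_0 .
$$
Fix $\zeta\notin\R$ and put $z=\Delta+\eps^2\zeta$. We claim that
$\eps\|(\cH-z)^{-1}\Xi(p)\|^2$ is bounded uniformly in $p$, and that
\begin{equation}\label{eq.resp}
\eps\,\|(\cH-z)^{-1}\Xi(p)\|^2\to|d^*|^2\,\|(H^*-\zeta)^{-1}\delta\|^2
\qquad\mbox{if }p/\eps\to0 .
\end{equation}

Each non-constant creation monomial of $\widetilde{j_0}$ contributes to
$\Xi(p)$ a vector of bounded norm, times its coefficient. Since $j_0$ is
quadratic, (\ref{eq.tilde}) gives $\|\Pi^\perp\Xi(p)\|\prec\eps$. It also
shows that $\Pi\Xi(p)$ corresponds to a function $d(x)$ with
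$\hat d(\theta)=\hat d_0(\theta,p)+\Op(\eps)$. Here $\hat d_0$ is a fixed
smooth function. By (\ref{eq.d}), the number $d'=v\cdot\hat d_0(0,0)$ has
modulus $|d^*|$.

Put $u=(h_\eps-\zeta)^{-1}\eps^{-3/2}d$. By (\ref{eq.schur}),
(\ref{eq.F}) and (\ref{eq.pair}),
$$
\eps^{1/2}\|(\cH-z)^{-1}\Xi(p)\|=(1+o(1))\|u\|+o(1).
$$
We split $u=u_0+u_1$ with $u_0=(\cK-\zeta)^{-1}\eps^{-3/2}d$. In the
variable $\xi=\theta/\eps$, the symbol of $(\cK-\zeta)^{-1}$ is bounded by
$C(1+|\xi|^2)^{-1}$, and $|\xi|\le C/\eps$. Hence $\|u_0\|\le C$ and
$\|u_0\|_*\le C\eps^{-1/2}$. The remainder solves
$$
(h_\eps-\zeta)u_1=(\eps^{-1}w-\cR)u_0 .
$$
By (\ref{eq.hardy2}) and (\ref{eq.rem}), the right hand side is bounded in
the dual norm of $\|\cdot\|_*$. So $\|u_1\|_*\le C$ by (\ref{eq.coer}).
These estimates do not depend on $p$, which proves the uniform bound.

Now let $p/\eps\to0$. The symbol of $(\cK-\zeta)^{-1}$ converges locally
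uniformly to $(\beta(\xi)-\zeta)^{-1}vv^*$. By dominated convergence of
Riemann sums, $u_0$ tends to $u_0^*=d'(\beta-\zeta)^{-1}\delta$ weakly,
with convergence of the norms, hence strongly. Along a subsequence, the
convergence principle applies to $u_1$, with $\tilde u=u_0+u_1$. Thus $u$
converges strongly to a function $u^*\in L^2$ such that
$$
\langle(H^*-\overline\zeta)\phi^*,u^*\rangle=d'\,\overline{\phi^*(0)}
\qquad\mbox{for all }\phi^*\in H^2(\R^3).
$$
This means that $u^*=d'(H^*-\zeta)^{-1}\delta$, and (\ref{eq.resp})
follows.

\step{Sixth step: conclusion.}
We take $R=L$, and choose $K$ so large that the errors in (\ref{eq.nf})
and (\ref{eq.tilde}) are smaller than $\eps^{10}L^{-6}$. The operator $U$
preserves charge and momentum. By (\ref{eq.apriori}), $\Omega_0$ is the
unique ground state of $\cH$, with a gap of order one. So the ground state
$\Omega$ of the neutral crystal is unique and, up to a phase,
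$\|\Omega-U\Omega_0\|\le C\eps^{10}L^{-6}$. Formula (\ref{eq.one}) gives
$\Delta_\eps=\Delta+\Op(\eps^3)$, and (a) follows from (\ref{eq.lev}).

Let $\mu_\eps$ be the measure whose integral against $f$ is the expression
under the limit in (\ref{eq.abs}). By the spectral theorem,
(\ref{eq.resp}) and (\ref{eq.mu}),
$$
\int\frac{\mu_\eps(dE)}{|E-\zeta|^2}
=\eps\,\|(\cH-z)^{-1}\Xi(0)\|^2+o(1)
\to|d^*|^2\int\frac{\mu^*(dE)}{|E-\zeta|^2}
$$
for every non-real $\zeta$. Consider a weak limit point of the bounded
measures $(1+E^2)^{-1}\mu_\eps$ on the compactified line. Letting
$\Im\zeta\to\infty$ shows that it has no mass at infinity. By the
Stieltjes inversion formula it equals $|d^*|^2(1+E^2)^{-1}\mu^*$. This
proves (b). $\Box$

\section{Crystals of arbitrary size}\label{sec.inf}

We now remove the upper bound on $L$. The light is a beam of width $\rho$,
much larger than an exciton:
$$
J_\rho=\sum_xb_\rho(x)\,\tau_xj_0,\qquad
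b_\rho(x)=\rho^{-3/2}b(x/\rho),
$$
where $b\in C_c^\infty(\R^3)$ is real and $\int b^2=1$. Let $\Gamma$ be
the orthogonal projection on the ground states of the neutral crystal,
divided by its rank.

\begin{theorem}\label{thm.inf}
Assume (\ref{a1}), fix $M$, and let $L$ be any function of $\eps$ with
$\eps L\to\infty$. There are numbers $\Delta\to2\gamma$ with the following
property. If $\eps\rho\to\infty$, $\rho\le\eps^{-M}$ and $\rho/L\to0$,
then for every $f\in C_c(\R)$
$$
\lim_{\eps\to0}\ \eps^{-3}\,\tr\Big(\Gamma J_\rho\,
f\Big(\frac{H-E_0-\Delta}{\eps^2}\Big)J_\rho\Big)
=|d^*|^2\int f\,d\mu^* .
$$
\end{theorem}

\begin{remark}\rm
Since $L(\eps)$ is arbitrary, the same limit is obtained if one first lets
$L\to\infty$ along a subsequence, at fixed $\eps$. We do not prove that
the infinite crystal has a spectral gap at fixed $\eps$, and we do not
identify $\Delta$ with (\ref{eq.gap}) in this generality. The proof only
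uses the fact that defects are very rare in a ground state.
\end{remark}

\noindent{\bf Proof of Theorem \ref{thm.inf}.}
Put $\eta=\eps^{M'}$ and $R=\min(L,1/\eta)$. We shall choose $M'$ large in
terms of $M$, and then $K$ large in terms of $M'$. Let $U$, $\cH$ and
$\Delta$ be associated with $H_R$ as in Section \ref{sec.main}. Up to a
constant,
$$
H=H_R+\eps V',\qquad V'=\frac12\sum w'(x-y)Q_xQ_y,\qquad w'=w-w_R .
$$
We have $0\le\omega\hat w'\le1_{0<|\theta|\le\eta}$, and $w'=0$ if $R=L$.
In particular $V'\ge0$ and $|\nabla\nabla w'|\le C\eta^3$. For a density
matrix $\Gamma$ we write $\|Y\|_\Gamma^2=\tr(\Gamma Y^*Y)$.

\step{First step: local structure of the ground states.}
By Lemma \ref{lem.alg}(b), the commutator of $q_x$ with an element of
$\cA$ is the divergence of the translates of a density. Using Lemma
\ref{lem.alg}(c) and the Taylor formula, we obtain
$$
U^*Q_xU=q_x+\sum_j\nabla_j^*\tau_x(D_j+r_j),
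$$
where the $D_j$ are densities and $\|r_j\|\prec\eps^K$. For $\theta\ne0$
we have $\|\sum_xe^{2i\pi\theta\cdot x}(\tau_xD_j)\Omega_0\|^2\prec L^3$.
At most $C\eta^3L^3$ frequencies lie in the support of $\hat w'$. Treating
$r_j$ with Parseval's identity, we find
$$
\langle U\Omega_0,V'U\Omega_0\rangle\prec(\eta^3+\eps^{2K})L^3 .
$$
We take $U\Omega_0$ as a trial state, and put
$\widetilde\Gamma=U^*\Gamma U$. For large $K$, (\ref{eq.nf}) gives
$$
\tr(\widetilde\Gamma\cH)+\eps\tr(\Gamma V')\prec\eps\eta^3L^3 .
$$
Both $\Gamma$ and $\widetilde\Gamma$ are translation invariant. The far
field $\cF_j=\nabla_jw'*Q$ satisfies $\sum_{x,j}\cF_j(x)^2\le2V'$. With
(\ref{eq.apriori}) we conclude that
\begin{equation}\label{eq.rare}
\|c_\alpha\|_{\widetilde\Gamma}+\|\cE_j(x)\|_{\widetilde\Gamma}
+\|\cF_j(x)\|_\Gamma\prec\eta^{3/2}.
\end{equation}
In particular, every non-constant monomial has expectation
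$\Op(\eta^{3/2})$ in $\widetilde\Gamma$. So for any polynomial $Y$,
\begin{equation}\label{eq.vac}
\big|\,\|Y\|_{\widetilde\Gamma}^2-\|Y\Omega_0\|^2\big|\prec\eta^{3/2}|Y|_0^2 .
\end{equation}

\step{Second step: a summable approximate solution.}
Subtract from $J_\rho$ the real constant which makes
$\Xi=\widetilde{J_\rho}\Omega_0$ orthogonal to $\Omega_0$. For small
$\eps$ this does not change the quantity in the theorem. Fix
$\zeta\notin\R$, and put $z=\Delta+\eps^2\zeta$ and
$\Phi=(\cH-z)^{-1}\Xi$. We have
$\Xi=L^{-3/2}\sum_p\hat b_\rho(p)\Xi(p)$. The weights
$L^{-3}|\hat b_\rho(p)|^2$ have total mass $1+o(1)$ and second moment
$O(\rho^{-2})=o(\eps^2)$. The fifth step of the preceding proof then gives
\begin{equation}\label{eq.Phi}
\eps\|\Phi\|^2\to|d^*|^2\|(H^*-\zeta)^{-1}\delta\|^2 .
\end{equation}
We claim that there is a creation polynomial $\cX$ such that
\begin{equation}\label{eq.X}
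\|\cX\Omega_0-\Phi\|\le\eps^3,\qquad
\|(\cH-z)\cX\Omega_0-\Xi\|\le\eps^2,\qquad |\cX|_2\prec\eps^{-C_0},
\end{equation}
where the exponent $C_0$ depends on $M$, but not on $M'$ or $K$.

Identify $Y\Omega_0$ with the creation polynomial $Y$. Call a linear map
{\em tame} if, in any bounded degree, it increases the degree by a bounded
amount and multiplies $|\cdot|_2$ by at most $\Op(\eps^{-C_1})$, for an
absolute constant $C_1$. We use three tame operators.

The first one is $(H_0-z)^{-1}\Pi^\perp$, by Lemma \ref{lem.alg}(e).

The second one is the operator $W'$ obtained by replacing $k$ with
$k1_{|x|\le\eps^{-20}}$ in the middle term of (\ref{eq.nfW}). It is tame
by Lemma \ref{lem.alg}(a), because the truncated kernel has $\ell^1$ norm
$O(\eps^{-20})$. The discarded part of $k$ has $\ell^2$ norm
$O(\eps^{10})$, so the proof of (\ref{eq.rel}) gives
$\|(W-W')1_{\cN\le n}\|\prec\eps^{10}$.

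The third one is $\sR_0=(\cK-\eps^{-1}w_R-\zeta)^{-1}$, acting on pairs.
Indeed, let $\varrho$ be the distance in $\Lambda^2$ to a given
configuration. The iterated commutators of $\varrho$ with $\cK$ are
$\Op(\eps^{-2})$, and $\|\sR_0\|\le C$. Hence, if $\varphi$ is a unit
vector supported on that configuration,
$\|\varrho^6\sR_0\varphi\|\prec\eps^{-12}$. The Cauchy--Schwarz inequality
gives the required weighted $\ell^1$ bound.

We now make three replacements in the formulas (\ref{eq.schur}) for
$\Phi$. First, $W$ is replaced by $W'$. Second, $\sR(z)$ is replaced by
the first twenty terms of its Born series about $(H_0-z)^{-1}\Pi^\perp$.
On vectors of bounded degree, the error is $\Op(\eps^{10})$. These two
changes turn $F(z)-z$ into $\eps^2(\sR_0^{-1}+\cR')$, where $\cR'$ is tame
and $\|\cR'-\cR\|\prec\eps$. By (\ref{eq.rem}), $\sR_0\cR'$ has norm
$\Op(\eps^{1/6})$ with respect to $\|\cdot\|_*$. Third, we replace
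$(\sR_0^{-1}+\cR')^{-1}$ by the first sixty terms of its Neumann series.

The result is a vector $\cX\Omega_0$ within $\eps^3$ of $\Phi$. It is the
image of $\Xi$ by a tame map, and $|\Xi|_2\prec\rho^{3/2}$. This gives the
first and last bounds of (\ref{eq.X}). The residual
$\Xi'=(\cH-z)\cX\Omega_0-\Xi$ has bounded degree, so that
$$
\|\Xi'\|^2=\langle(\cH-\overline z)\Xi',\cX\Omega_0-\Phi\rangle
\prec\eps^3\|\Xi'\| ,
$$
which gives the second one.

\step{Third step: back to the true ground states.}
Put $Y=[\cH,\cX]-z\cX-\widetilde{J_\rho}$, so that $Y\Omega_0=\Xi'$. By
(\ref{eq.nfW}) and Lemma \ref{lem.alg}(a),(b), after moving the fields to
the right,
$$
Y=Y_0+\sum_{x,j}Y_{x,j}\,\cE_j(x),\qquad
|Y_0|_0+\sum_{x,j}|Y_{x,j}|_0\prec\eps^{-C_0},
$$
where $C_0$ has been increased if necessary. Note that
$Y_0\Omega_0=\Xi'$. We choose $M'>2C_0+10$. Then (\ref{eq.rare}) and
(\ref{eq.vac}) give
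\begin{equation}\label{eq.Y}
\|Y\|_{\widetilde\Gamma}\le C\eps^2,\qquad
\|\cX\|_{\widetilde\Gamma}=\|\Phi\|+o(1).
\end{equation}

Let $\cX'$ be the sum of the terms of order less than $K$ in the expansion
of $U\cX U^*$, so that $|\cX'|_2\prec\eps^{-C_0}$. The identity
$$
e^{-S}[H_R,e^S\cX e^{-S}]e^S=[e^{-S}H_Re^S,\cX]
$$
holds order by order in $\eps$, with $\cX$ counted as of order zero. Since
$H_R\in R^2\cA$ and $\cH\in R^2\cA$, Lemma \ref{lem.alg}(a) bounds the
coefficients of both sides by $\Op(R^2|\cX|_0)$ in the norm $|\cdot|_0$.
The Taylor formula therefore yields
\begin{equation}\label{eq.back}
\|U^*[H_R,\cX']U-[\cH,\cX]\|+\|U^*\cX'U-\cX\|
+\|U^*J_\rho U-\widetilde{J_\rho}\|\prec\eps^KR^2\eps^{-C_0},
\end{equation}
which is at most $\eps^2$ for large $K$.

It remains to estimate the effect of $V'$. By Lemma \ref{lem.alg},
$[Q_x,\cX']=\sum_j\nabla_j^*\cX_j(x)$ with
$\sum_{x,j}|\cX_j(x)|_1\prec\eps^{-C_0}$. Hence
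$$
[V',\cX']=\frac12\sum_{x,j}\big(\cF_j(x)\cX_j(x)+\cX_j(x)\cF_j(x)\big).
$$
The same lemma and the bound on $\nabla\nabla w'$ give
$\|[\cF_j(x),\cX_j(x)]\|\prec\eta^3|\cX_j(x)|_1$. By (\ref{eq.rare}),
$\|[V',\cX']\|_\Gamma\prec\eta^{3/2}\eps^{-C_0}$.

Since $H\Gamma=E_0\Gamma$, this bound, (\ref{eq.Y}) and (\ref{eq.back})
imply
$$
\|(H-E_0-z)\cX'-J_\rho\|_\Gamma\le C\eps^2 .
$$
As $|\Im z|=\eps^2|\Im\zeta|$, it follows that
$\|(H-E_0-z)^{-1}J_\rho\|_\Gamma=\|\Phi\|+O(1)$. By (\ref{eq.Phi}),
$$
\eps\,\|(H-E_0-z)^{-1}J_\rho\|_\Gamma^2\to
|d^*|^2\int\frac{\mu^*(dE)}{|E-\zeta|^2}
$$
for every non-real $\zeta$. We conclude as in the sixth step of the proof
of Theorem \ref{thm.main}. $\Box$

\begin{thebibliography}{99}

\bibitem{ap} G. Allaire, A. Piatnitski,
{\em Homogenization of the Schr\"odinger equation and effective mass
theorems}, Comm. Math. Phys. 258, 1--22 (2005).

\bibitem{av} G. Allaire, M. Vanninathan,
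{\em Homogenization of the Schr\"odinger equation with a time oscillating
potential}, arXiv:math-ph/0510083 (2005).

\bibitem{cl} E. Canc\`es, M. Lewin,
{\em The dielectric permittivity of crystals in the reduced Hartree--Fock
approximation}, Arch. Ration. Mech. Anal. 197, 139--177 (2010).

\bibitem{cdr} H. D. Cornean, P. Duclos, B. Ricaud,
{\em Effective models for excitons in carbon nanotubes},
Ann. Henri Poincar\'e 8, 135--163 (2007).

\bibitem{dffr} N. Datta, R. Fern\'andez, J. Fr\"ohlich, L. Rey-Bellet,
{\em Low-temperature phase diagrams of quantum lattice systems II},
Helv. Phys. Acta 69, 752--820 (1996).

\bibitem{ds} W. De Roeck, M. Salmhofer,
{\em Persistence of exponential decay and spectral gaps for interacting
fermions}, Comm. Math. Phys. 365, 773--796 (2019).

\bibitem{elliott} R. J. Elliott,
{\em Intensity of optical absorption by excitons},
Phys. Rev. 108, 1384--1389 (1957).

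\bibitem{fmp} D. Fiorenza, D. Monaco, G. Panati,
{\em Construction of real-valued localized composite Wannier functions for
insulators}, Ann. Henri Poincar\'e 17, 63--97 (2016).

\bibitem{hastings} M. B. Hastings,
{\em The stability of free Fermi Hamiltonians},
J. Math. Phys. 60, 042201 (2019).

\bibitem{lsm} E. Lieb, T. Schultz, D. Mattis,
{\em Two soluble models of an antiferromagnetic chain},
Ann. Physics 16, 407--466 (1961).

\bibitem{sr} L. J. Sham, T. M. Rice,
{\em Many-particle derivation of the effective-mass equation for the
Wannier exciton}, Phys. Rev. 144, 708--714 (1966).

\bibitem{teufel} S. Teufel,
{\em Non-equilibrium almost-stationary states and linear response for
gapped quantum systems}, Comm. Math. Phys. 373, 621--653 (2020).

\bibitem{wannier} G. H. Wannier,
{\em The structure of electronic excitation levels in insulating
crystals}, Phys. Rev. 52, 191--197 (1937).

\bibitem{yarotsky} D. A. Yarotsky,
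{\em Quasi-particles in weak perturbations of non-interacting quantum
lattice systems}, arXiv:math-ph/0411042 (2004).

\bibitem{yc} P. Y. Yu, M. Cardona,
{\em Fundamentals of semiconductors}, Springer, Berlin (2001).

\end{thebibliography}

\end{document}
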